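# The irrationality exponent of a Mahler number is rational

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the irrationality exponents of irrational Mahler numbers are exactly the rational numbers $\ge2$. This solves a problem of Bugeaud, Han, Wen and Yao and answers a question of Adamczewski and Rivoal on automatic numbers. We also replace the Hankel-determinant bound of Bugeaud, Han, Wen and Yao by an exact formula. The formula holds at rational points $a/b$ with $0<|a|<b$, and it extends to Mahler systems with large Galois group. In particular, the Rudin–Shapiro and Baum–Sweet numbers have irrationality exponent $2$.

## 1. Introduction

A *Mahler function* is a series $f\in\mathbb Q[[z]]$ satisfying $\sum_{i=0}^nP_i(z)f(z^{d^i})=0$, where $d\ge2$, $n\geq1$, $P_i\in\mathbb Q[z]$ and $P_0P_n\ne0$. It converges near $0$ and is meromorphic in the unit disc. Its values at the points $1/b$, with $b\ge2$ an integer, are the *Mahler numbers*. They include all automatic numbers [Be].

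We write $\mu(\xi)$ for the irrationality exponent of $\xi$. Throughout,
$$\alpha=\frac ab,\qquad \gcd(a,b)=1,\quad 0<|a|<b,\qquad \lambda=1-\frac{\log|a|}{\log b}\in(0,1].$$

Let $g=\sum c_jz^j$ be a non-rational power series over a field. By Kronecker's theorem, infinitely many Hankel determinants $H_n(g)=\det(c_{i+j})_{0\le i,j<n}$ are nonzero. Let $n_1<n_2<\cdots$ be their indices, and put $\rho(g)=\limsup n_{i+1}/n_i$.

### Previous results

Let $f$ be non-rational and satisfy a first-order equation $f(z)=A(z)f(z^d)+B(z)$ with $A,B\in\mathbb Q(z)$. Put $\rho=\rho(f)$. Under integrality and regularity assumptions, Bugeaud, Han, Wen and Yao [BHWY, Theorem 4.1] proved
$$\mu(f(1/b))\le(1+\rho)\min(\rho^2,d).$$
They noted a weaker bound at $a/b$ for $|a|<\sqrt b$.

For $B=0$, Badziahin [Ba] proved that $\mu(f(1/b))=1+\rho$ at regular points, and that this number is rational. Rajchert [Ra] extended the formula to $B\neq0$.

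For equations of arbitrary order, the exponent is known to be finite [AC, BBC, AF]. Adamczewski and Rivoal [AR] gave upper bounds for the Rudin–Shapiro and Baum–Sweet numbers, whose equations have order two.

Bugeaud [Bu] showed that every rational number $\ge2$ is the exponent of an automatic number. Adamczewski and Rivoal asked whether the exponent of an automatic number is always rational. Problem 1.2 of [BHWY] asks for the set of exponents of all irrational Mahler numbers.

### New results

**Theorem A.** *Let $f$ be any Mahler function. Suppose that $\alpha$ is not a pole of $f$ and that $f(\alpha)$ is irrational. Then $\mu(f(\alpha))=2$ or $\mu(f(\alpha))\in\lambda\mathbb Q$.*

Since $\lambda=1$ for $\alpha=1/b$, Theorem A and [Bu] settle both questions.

**Corollary 1.** *The set of irrationality exponents of irrational Mahler numbers is $\mathbb Q\cap[2,\infty)$. The same holds for irrational automatic numbers.*

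Next let $F=(f_1,\dots,f_m)^T$ be a vector of convergent series in $\mathbb Q[[z]]$, not all rational, with
$$F(z)=A(z)F(z^d)+B(z),\qquad A\in GL_m(\mathbb Q(z)),\quad B\in\mathbb Q(z)^m.$$
Call $\alpha$ *regular* if $A$, $A^{-1}$ and $B$ are defined at every $\alpha^{d^k}$, $k\ge0$. Put $\rho(F)=\rho(X_1f_1+\dots+X_mf_m)$, where the $X_i$ are indeterminates. Let $G$ be the difference Galois group of $Z(z)=A(z)Z(z^d)$ over $\bigcup_n\overline{\mathbb Q}(z^{1/n})$.

**Theorem B.** *Assume that $G\supseteq SL_m$, which is no condition when $m=1$. For every regular $\alpha$ and every nonzero row vector $\ell\in\mathbb Q^m$, the number $\ell F(\alpha)$ is irrational, and*
$$\mu(\ell F(\alpha))=\max\{2,\ \lambda(1+\rho(F))\}.$$

**Corollary 2.** *Let $f$ be non-rational and satisfy a first-order equation. If $\alpha$ is not a pole of $f$, then either $f(\alpha)\in\mathbb Q$ or $\mu(f(\alpha))=\max\{2,\lambda(1+\rho(f))\}$.*

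**Corollary 3.** *The Rudin–Shapiro, Baum–Sweet, Thue–Morse, regular paperfolding and Stern series take values of irrationality exponent $2$ at every rational $\alpha$ with $0<|\alpha|<1$.*

For example, $\prod_{n\ge0}(1-(2/3)^{2^n})$ has exponent $2$.

Some hypothesis on $G$ is necessary in Theorem B. The vector $F=(\sum z^{4^n},\prod(1-z^{2^n}))^T$ has $\rho(F)=1$, whereas $\mu(\sum b^{-4^n})\ge4$.

### Method

The Subspace Theorem shows that the approximations of exponent at least $2+\varepsilon$ belong to finitely many sequences, each a rational function of the orbit of the Mahler system. We then show that the heights and the errors along these sequences have rational growth rates.

Several ideas are borrowed. Applying the Subspace Theorem to many multiples by powers of an $S$-unit is an idea of Corvaja and Zannier [CZ]. The gcd estimate in Proposition 7 is modelled on [BCZ] and [Le]. The use of monomials in moving coefficients is Steinmetz's device from Nevanlinna theory; see [Vo]. Roots of unity are treated separately in §4, as they are in [Ba].

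## 2. Notation and quoted results

We use the usual absolute values $|\cdot|_v$ of $\mathbb Q$ and the logarithmic Weil height $h$ on $\mathbb Q$ and on projective space. For $r\in\mathbb Q^*$, the sum of $\log|r|_v$ over any set of places has absolute value at most $h(r)$.

Sequences $u=(u_k)$ are identified when they agree for large $k$. The shift is $(\sigma u)_k=u_{k+1}$. The ring of rational sequences, with this identification, is $\mathcal S$.

**(ST) Subspace Theorem** [BG, Ch. 7]. Let $S\ni\infty$ be a finite set of places and let $\delta>0$. For $v\in S$, let $L_{v,1},\dots,L_{v,n}$ be independent rational linear forms in $n$ variables. The nonzero $\mathbf X\in\mathbb Q^n$ with
$$\Delta(\mathbf X):=\sum_{v\in S}\sum_i\log|L_{v,i}(\mathbf X)|_v+n\sum_{v\notin S}\log\max_i|X_i|_v<-\delta h(\mathbf X)$$
lie in finitely many hyperplanes.

**(GX) Ghioca–Xie** [GX, Cor. 1.3]. Let $\beta\in\overline{\mathbb Q}^*$ not be a root of unity, and put $x=(\beta^{d^k})_k$. If a sequence $u$ of algebraic numbers satisfies a nontrivial linear recurrence over $\overline{\mathbb Q}(x)$, then $\{k:u_k=0\}$ is eventually periodic. This applies to every element of a finite-dimensional $\sigma$-stable space of sequences over $\mathbb Q(x)$ or $\overline{\mathbb Q}(x)$.

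**(PV) Picard–Vessiot theory** [PS, Thm. 1.13 and Cor. 1.24]. Let $\Bbbk$ be a field with an automorphism $\sigma$ whose fixed field is $\overline{\mathbb Q}$. Let $\mathcal R=\Bbbk[Y,1/\det Y]$ be a nonzero ring with an automorphism extending $\sigma$, such that $\sigma Y=YA$ with $A\in GL_m(\Bbbk)$. It is a *Picard–Vessiot ring* if it has no nontrivial $\sigma$-stable ideal.

* This holds if $\mathcal R$ is a domain whose fraction field has fixed field $\overline{\mathbb Q}$.
* If it holds, then $\operatorname{Spec}(\mathcal R\otimes_\Bbbk\overline\Bbbk)$ is a coset $G_{\overline\Bbbk}Y_*$ in $GL_m$. Here the linear algebraic group $G$ is the Galois group of $Z=A\,\sigma Z$.

**(Q) Formal $q$-difference systems** [PR, Sa]. Let $q>1$ and $C\in GL_s(\mathbb C((\tau)))$. There are $n\ge1$ and $U\in GL_s(\mathbb C((\tau^{1/n})))$ such that $U(\tau)^{-1}C(\tau)U(q\tau)$ is block diagonal with blocks $\tau^{\mu_i}C_i$. The $\mu_i\in\frac1n\mathbb Z$ are distinct, and the $C_i$ are constant invertible matrices.

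**(H) Hankel determinants.** For a non-rational $g\in\Bbbk[[z]]$, over any field $\Bbbk$,
$$1+\rho(g)=\limsup_{r\in\Bbbk(z),\ \deg r\to\infty}\frac{\operatorname{ord}_0(g-r)}{\deg r}.$$
This is classical. The convergents of $w^{-1}g(1/w)$ have degrees $n_i$ and approximate it to order $n_i+n_{i+1}$. By Legendre's criterion, any other fraction of degree $n$ approximates it to order at most $2n$. The change of variable alters degrees and orders by at most $1$.

**Orders and degrees of vectors.** The order of a vector at a point is the minimum of the orders of its entries. For a nonzero vector $g$ of rational functions, put
$$\deg g=-\sum_{\beta\in\mathbb P^1(\overline{\mathbb Q})}\operatorname{ord}_\beta g.$$
This is the largest degree of an entry, once $g$ is scaled to have polynomial entries with no common factor.

## 3. Three consequences of the Subspace Theorem

Put $\lambda_v=\log|\alpha|_v/\log b$ and $S=\{v:\lambda_v\ne0\}$. Then $\lambda_\infty=-\lambda$. The positive $\lambda_v$ sum to $1$, and the negative ones sum to $-1$.

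Let $t\in\mathcal S$ satisfy
$$\log|t_k|_v=\lambda_vT_k\quad\text{for all }v,\qquad T_k\to\infty.\tag{1}$$
Thus $t_k$ is an $S$-unit of height $T_k$. Put $L=\mathbb Q(t)\subset\mathcal S$. We call a ring $R=L[y_1,\dots,y_e]\subset\mathcal S$ *admissible* if:

* $h(y_{i,k})=O(T_k)$ for each $i$;
* every nonzero element of $R$ has only finitely many zero terms.

In this section $R$ is admissible. It is a domain, its fraction field $K$ lies in $\mathcal S$, and $h(u_k)=O(T_k)$ for each $u\in K$.

Let $W_E$ be the $L$-span of the monomials of degree at most $E$ in the $y_i$, and put $s_E=\dim_LW_E$. Since $s_E$ grows at most polynomially,
$$\liminf_{E\to\infty}s_{E+j}/s_E=1\quad\text{for each }j.\tag{2}$$
Fix an $L$-basis $w_1,w_2,\dots$ of $R$ whose first $s_E$ elements span $W_E$, for every $E$. Orders and degrees of elements of $R$, or of pairs of elements, refer to their coordinate vectors in this basis.

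Let $\mathcal O\supset L$ be the field of series in $\mathbb Q((t))$ that converge in a punctured complex neighbourhood of $0$. An element $u=\sum g_iw_i$ of $R\otimes_L\mathcal O$ defines the real sequence $u_k=\sum g_i(t_k)w_{i,k}$. This evaluation is a ring homomorphism.

Terms $O(1)$, and the threshold implicit in "for large $k$", may depend on all data fixed before $k$. The constants $C$ are uniform as stated.

**Lemma 4.** *Let $V\subset R$ be a nonzero finite-dimensional $\mathbb Q$-space, with bases $\mathcal B$ and $\mathcal B_v$ for $v\in S$. For large $k$,*
$$\sum_{v\in S}\sum_{u\in\mathcal B_v}\log|u_k|_v+\dim V\sum_{v\notin S}\log\max_{u\in\mathcal B}|u_k|_v\ge-T_k.$$

*Proof.* The points $(u_k)_{u\in\mathcal B}$ have height $O(T_k)$. By admissibility, a given hyperplane contains them for only finitely many $k$. Apply (ST). ∎

### Sizes

**Proposition 5.** *For every $E$ there is a constant $C$ with the following property. Let $v\in S$. Put $\beta=0$ if $\lambda_v<0$, and $\beta=\infty$ if $\lambda_v>0$. Let $u$ be a nonzero element of $W_E$, or of $W_E\otimes_L\mathcal O$ if $v=\infty$. Then for large $k$,*
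$$\Big|\log|u_k|_v+|\lambda_v|\operatorname{ord}_\beta(u)\,T_k\Big|\le CT_k.$$

*Proof.* Let $\tau=t$ if $\beta=0$, and $\tau=1/t$ otherwise. Put $s=s_E$, and choose $c>0$ with $\sum_{i\le s}h(w_{i,k})\le cT_k$ for large $k$.

After multiplying by a power of $\tau$ and renumbering, we may assume that $u=\sum_{i\le s}g_i(\tau)w_i$, where the $g_i$ are $v$-adically convergent power series and $g_1(0)\ne0$. Then $\log|u_k|_v\le cT_k+O(1)$.

For the lower bound, let $u'$ be obtained by truncating each $g_i$ modulo $\tau^M$, where $M\ge1$. Let $V$ have basis
$$\mathcal B=\{\tau^jw_i:0\le j<2M,\ i\le s\}.$$
Use $\mathcal B$ at every place of $S$ other than $v$. At $v$, replace $\tau^jw_1$ by $\tau^ju'$ for $0\le j<M$. This gives a basis because $g_1(0)\ne0$.

In Lemma 4 the powers of $\tau_k$ cancel by the product formula, so
$$M(\log|u'_k|_v-\log|w_{1,k}|_v)+2McT_k+2MscT_k\ge-T_k.$$
Hence $\log|u_k'|_v\ge-C'T_k$, where $C'=(2s+3)c+1$ is independent of $M$ and $u$. On the other hand,
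$$\log|u_k-u_k'|_v\le(c-M|\lambda_v|)T_k+O(1).$$
Choosing $M$ with $M|\lambda_v|>c+C'$ finishes the proof. ∎

### Good approximations

**Proposition 6.** *Let $\eta\in W_1\otimes_L\mathcal O$ and $\varepsilon>0$. There are $E$ and $N_0>0$ with the following property. For every $N_1>N_0$ there is a finite set $\mathcal F$ of quotients of elements of $W_E$ such that, for large $k$, every integer solution $(p,q)$ of*
$$N_0T_k\le\log q\le N_1T_k,\qquad|\eta_k-p/q|\le q^{-2-\varepsilon}$$
*satisfies $p/q=r_k$ for some $r\in\mathcal F$.*

The integers $p,q$ need not be coprime. Note that $E$ does not depend on $N_1$.

*Proof.* By (2), choose $E$ such that $s=s_{E-1}$ and $s'=s_E$ satisfy
$$\gamma:=(1+\varepsilon)s-s'>0.$$
Divide $w_1,\dots,w_{s'}$ by a large power of $t$ to obtain a basis $(w_l')$ of $W_E$ for which
$$\eta w_i=\sum_{l\le s'}g_{il}(t)w_l'\qquad(i\le s),$$
with convergent power series $g_{il}$. Choose $c>0$ such that the heights of these $w_{i,k}$ and $w'_{l,k}$ sum to at most $cT_k$ for large $k$. Put $N_0=(18s'c+4)/\gamma$.

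Given $N_1$, choose integers $M\ge(2+\varepsilon)N_1/\lambda$ and $D\ge\max(M,2Ms'/\gamma)$. To a solution $(k,p,q)$ attach the point $\mathbf X$ with coordinates
$$p\,t_k^jw_{i,k}\quad(0\le j<D,\ i\le s),\qquad q\,t_k^jw'_{l,k}\quad(0\le j<D+M,\ l\le s').$$
It has $n\le3Ds'$ coordinates and height $O(T_k)$.

Use the coordinate forms at all places of $S$, with one exception. At $\infty$, replace the coordinates of the first kind by the forms with values
$$t_k^j\Big(p\,w_{i,k}-q\sum_lg_{il}^{[M]}(t_k)\,w'_{l,k}\Big),$$
where $g^{[M]}$ denotes truncation modulo $t^M$. The resulting forms are independent and have fixed rational coefficients. By the choice of $M$, the bracket equals
$$(p-q\eta_k)w_{i,k}+O\big(q\,e^{(c-\lambda M)T_k}\big)=O\big(q^{-1-\varepsilon}e^{cT_k}\big).$$

The powers of $t_k$ again cancel on summing over $S$. Each index of the first kind therefore contributes at most $-(1+\varepsilon)\log q+2cT_k+O(1)$ to $\Delta(\mathbf X)$. Each index of the second kind contributes at most $\log q+cT_k$. The places outside $S$ contribute at most $ncT_k$. Thus
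$$\begin{aligned}\Delta(\mathbf X)&\le(-D\gamma+Ms')\log q+3ncT_k+O(1)\\&\le-\tfrac12D\gamma N_0T_k+9Ds'cT_k+O(1)=-2DT_k+O(1).\end{aligned}$$

By (ST), for large $k$ the points $\mathbf X$ lie in finitely many hyperplanes. Each hyperplane gives a relation $pQ_k=qP_k$, with fixed $P,Q\in W_E$ not both zero. If $Q=0$, this relation holds for only finitely many $k$. Otherwise we put $P/Q$ into $\mathcal F$. ∎

### Heights

Call nonzero elements $P,Q\in R$ *coprime* if $PR\cap QR=PQR$.

**Proposition 7.** *Assume that $R$ is normal and that $R\otimes_L\overline L$ is a domain. For every $E$ and $0<\varepsilon<1$ there is a constant $C$ such that, for all coprime $P,Q\in W_E$ and all large $k$,*
$$\big((1-\varepsilon)n-C\big)T_k\le h(P_k/Q_k)\le(n+C)T_k,\qquad\text{where }n=\deg(P,Q).$$

*Proof.* The constants $C_i$ below are independent of $P,Q$. Scale $(P,Q)$ so that its coordinates are polynomials with no common factor. Their largest degree is $n$, and the upper bound follows at once.

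We have $\operatorname{ord}_0(P,Q)=0$ and $\operatorname{ord}_\infty(P,Q)=-n$. Proposition 5 therefore gives
$$\sum_{v\in S}\log\max(|P_k|_v,|Q_k|_v)\ge(n-C_0)T_k.$$
It suffices to prove that
$$\Gamma_k:=\sum_{v\notin S}\log\max(|P_k|_v,|Q_k|_v)\ge-(\varepsilon n+C)T_k.\tag{3}$$
We may assume that $n$ exceeds a fixed constant, since otherwise the proposition's lower bound follows from $h\ge0$. By (2), choose $E'$ such that $s=s_{E'}$ and $s'=s_{E+E'}$ satisfy $s'\le(1+\varepsilon/4)s$.

*Step 1. There is $C_1$ such that every nonzero $(u,u')\in W_{E'}^2$ with $Qu=Pu'$ has $\deg(u,u')\ge n-C_1$.*

By coprimality, $(u,u')=(gP,gQ)$ for some $g\in R$. Embed $\operatorname{Spec}R$ as a dense open subset of a normal projective $L$-variety. Each of the finitely many boundary divisors defines a valuation trivial on $L$. Such a valuation takes finitely many values on a finite-dimensional $L$-space. So the poles of $g=u/P$ are bounded by a fixed divisor, and $g\in W_{E''}$ for some $E''$ depending only on $E,E'$.

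Since $R\otimes_L\overline L$ is a domain, multiplication defines a morphism
$$\mathbb P(W_{E''})\times\mathbb P(W_E^2)\longrightarrow\mathbb P(W_{E+E''}^2)$$
of bidegree $(1,1)$. Now $\deg$ is the Weil height over the function field $L$. By functoriality of heights [La, Ch. 4], the difference $\deg(gP,gQ)-\deg g-\deg(P,Q)$ is uniformly bounded. As $\deg g\ge0$, Step 1 follows.

*Step 2. Proof of (3).*

Choose a basis $(w_l')$ of $W_{E+E'}$ in which all products $w_iw_j$, with $i\le s_E$ and $j\le s$, have polynomial coordinates. Enlarge $C_1$ to a positive integer that bounds their degrees. Assume $n\ge2C_1$, and put $D=n-C_1$. By Step 1, the family
$$\mathcal B=\{Pt^jw_i,\ Qt^jw_i:0\le j<D,\ i\le s\}$$
is linearly independent over $\mathbb Q$. Its span $V$ has dimension $2Ds\ge ns$. It lies in the $\mathbb Q$-span of the $t^jw_l'$ with $0\le j<2n$, where it has codimension
$$\kappa=2ns'-2Ds\le(\varepsilon n/2+2C_1)s.$$

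Filter $V$ by the lowest power of $t$ that occurs, and let $a_j$ be the dimension of the $j$-th graded piece. Define $b_j$ in the same way using the highest power. Then $a_j,b_j\le s'$ and $\sum a_j=\sum b_j=\dim V$. Consequently,
$$\sum_{j<2n}j(b_j-a_j)\le\sum_{j<2n}j(s'-a_j)\le2n\kappa\le(\varepsilon n+4C_1)\dim V.$$

Take $\mathcal B_v$ adapted to the first filtration if $\lambda_v<0$, and to the second if $\lambda_v>0$. An element $u\in\mathcal B_v$ of level $j$ satisfies $\log|u_k|_v\le(j\lambda_v+C_2)T_k$ for large $k$. Hence
$$\sum_{v\in S}\sum_{u\in\mathcal B_v}\log|u_k|_v\le(\varepsilon n+C_3)(\dim V)T_k.$$
Also,
$$\sum_{v\notin S}\log\max_{u\in\mathcal B}|u_k|_v\le\Gamma_k+C_4T_k.$$
Lemma 4 now gives (3). ∎

## 4. Two rational limits

**Proposition 8.** *Let $B\in GL_s(\overline{\mathbb Q}(t))$ and $c\in\overline{\mathbb Q}^*$. Put $(\phi g)(t)=B(t)g(ct^d)$.*

1. *For nonzero $g\in\overline{\mathbb Q}((t))^s$, the limit $\nu(g)=\lim_jd^{-j}\operatorname{ord}_0\phi^jg$ exists and is rational.*
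2. *For nonzero $g\in\overline{\mathbb Q}(t)^s$, the limit $\lim_jd^{-j}\deg\phi^jg$ exists and is rational.*

*Proof of 1.* The difference $\operatorname{ord}_0\phi g-d\operatorname{ord}_0g$ is bounded independently of $g$. So $\nu(g)$ exists and is finite. With $\nu(0)=\infty$, and for scalars $u$, we have
$$\nu(\phi g)=d\,\nu(g),\qquad\nu(ug)=\operatorname{ord}_0u+\nu(g),\qquad\nu(g+g')\ge\min(\nu(g),\nu(g')).$$
By the last two properties, vectors whose $\nu$-values are distinct modulo $\mathbb Z$ are linearly independent. Hence two of the numbers $\nu(g),d\nu(g),\dots,d^s\nu(g)$ are congruent modulo $\mathbb Z$. So $\nu(g)\in\mathbb Q$.

*Proof of 2.* After rescaling $t$, assume $c=1$. Multiplying $B$ or $g$ by a nonzero rational function does not change $\deg\phi^jg$, so assume that both have polynomial entries. Put
$$B_j(t)=B(t)B(t^d)\cdots B(t^{d^{j-1}}),\qquad g_j=\phi^jg=B_j(t)g(t^{d^j}),\qquad o_j(\beta)=\operatorname{ord}_\beta g_j.$$

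The integer $e_j(\beta)=\operatorname{ord}_\beta g_{j+1}-\operatorname{ord}_\beta\big(g_j(t^d)\big)$ is bounded in $j$. It vanishes for $\beta$ outside a fixed finite set. Since $\deg g_{j+1}-d\deg g_j=-\sum_\beta e_j(\beta)$, the limit exists and equals
$$\deg g-\sum_\beta\sum_{j\ge0}e_j(\beta)d^{-j-1}.$$
We show that each inner sum is rational.

For $\beta=0$, the sum telescopes to $\nu(g)-o_0(0)$, which is rational by part 1. The case $\beta=\infty$ is the same, with $1/t$ in place of $t$.

For other $\beta$, we have $e_j(\beta)=o_{j+1}(\beta)-o_j(\beta^d)$. It therefore suffices to prove the following claim.

> For each $\beta\in\overline{\mathbb Q}^*$ there is a modulus such that, on each residue class, the integer $o_j(\beta)$ is an affine function of $j$ for large $j$.

*Case 1: $\beta$ is not a root of unity.* The points $x_j=\beta^{d^j}$ are distinct. Multiplying $g_j$ by the adjugate of $B_j$ gives
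$$0\le o_j(\beta)\le\sum_{i<j}\operatorname{ord}_{x_i}\det B+\operatorname{ord}_{x_j}g,$$
so $o_j(\beta)$ is bounded. Put $M_j(\tau)=B_j(\beta e^{\tau/d^j})$. Then
$$M_{j+1}(\tau)=M_j(\tau/d)\,B(x_je^{\tau/d}),\qquad g_j(\beta e^{\tau/d^j})=M_j(\tau)\,g(x_je^\tau).$$

Fix $n$, and regard the Taylor coefficients of order less than $n$ of the entries of $M_j$ as sequences in $j$. By the first identity, they span a finite-dimensional shift-stable $\overline{\mathbb Q}(x)$-space. By the second, this space contains the coefficients of order less than $n$ of $g_j(\beta e^{\tau/d^j})$. By (GX), the set $\{j:o_j(\beta)\ge n\}$ is eventually periodic. Hence the bounded sequence $o_j(\beta)$ is eventually periodic.

*Case 2: $\beta$ is a root of unity.* Choose $i_0\geq0$ and $p\ge1$ such that $\zeta=\beta^{d^{i_0}}$ satisfies $\zeta^q=\zeta$, where $q=d^p$. Fix $0\le j_0<p$, and put $\omega_l(\tau)=g_{j_0+pl}(\zeta e^\tau)$. Then
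$$\omega_{l+1}(\tau)=B_p(\zeta e^\tau)\,\omega_l(q\tau),\qquad o_{i_0+j_0+pl}(\beta)=\operatorname{ord}_{\tau=0}(J\omega_l),$$
where $J(\tau)=B_{i_0}(\beta e^{\tau/d^{i_0}})$.

Apply (Q) to $B_p(\zeta e^\tau)$. The $i$-th block of $U^{-1}\omega_l$ is
$$\tau^{\mu_il}\,q^{\mu_il(l-1)/2}\,C_i^{\,l}\,\theta_i(q^l\tau),$$
where $\theta_i$ is the $i$-th block of $U^{-1}\omega_0$. So each entry of $J\omega_l$ has the form
$$\sum_i\tau^{\mu_il}q^{\mu_il(l-1)/2}\sum_{r\ge r_0}c_{i,r}(l)\,\tau^{r/n},\tag{4}$$
with $r_0$ independent of $l$. Each $c_{i,r}$ is a linear recurrence sequence. Its characteristic roots lie in the multiplicative group generated by $q^{1/n}$ and the eigenvalues of the matrices $C_i$.

This group is finitely generated. Restrict $l$ to a residue class modulo the order of its torsion subgroup. All the recurrences then become non-degenerate. By the Skolem–Mahler–Lech theorem, each of them is identically zero or has finitely many zeros.

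Thus each inner sum in (4) is identically zero or has eventually constant order. Since the $\mu_i$ are distinct, (4) is identically zero or has eventually affine order. The minimum over the entries of the nonzero vector $J\omega_l$ is then eventually affine. This proves the claim. ∎

## 5. Proof of Theorem A

Put $\xi=f(\alpha)$.

### 5.1. Reduction to a regular point

The vector $F=(f(z),\dots,f(z^{d^{n-1}}))^T$ satisfies $F(z)=A(z)F(z^d)$, with $A$ invertible over $\mathbb Q(z)$. Choose $k_0$ so large that $\alpha'=\alpha^{d^{k_0}}$ is regular and lies in the disc of convergence of $F$.

We have $f(z)=\ell(z)F(z^{d^{k_0}})$ for a row vector $\ell(z)$ over $\mathbb Q(z)$, which may have a pole at $\alpha$. Expanding at $\alpha$ shows that $\xi$ is a rational linear combination of the entries of finitely many vectors $(\vartheta^iF)(\alpha')$, $0\le i\le i_1$, where $\vartheta=z\,\frac{\mathrm d}{\mathrm dz}$.

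The vector $(F,\vartheta F,\dots,\vartheta^{i_1}F)$ satisfies a block triangular Mahler system with diagonal blocks $d^iA$, and $\alpha'$ is regular for it. Replacing $\alpha$ by $\alpha'$ does not change $\lambda$. We may therefore assume that
$$F(z)=A(z)F(z^d),\qquad\alpha\text{ is regular},\qquad\xi=\ell F(\alpha)\text{ with }\ell\in\mathbb Q^m.$$
Put $x_k=\alpha^{d^k}$ and $Y_k=A(x_0)\cdots A(x_{k-1})$. Then
$$\xi=\ell Y_kF(x_k),\qquad\sigma Y=YA(x).\tag{5}$$
The entries of $Y_k$ have height $O(1+d+\dots+d^{k-1})=O(d^k)$.

### 5.2. An admissible ring

Let $R_0=\mathbb Q(x)[Y,1/\det Y]\subset\mathcal S$. By (5), it is a union of finite-dimensional $\sigma$-stable spaces, so (GX) applies to its elements.

Let $I_e$ be the ideal of elements that vanish at all large multiples of $e$. Since $R_0$ is Noetherian, the increasing chain $(I_{n!})_n$ becomes constant, say from $e=n_0!$ on.

Suppose that $u\in R_0$ vanishes at infinitely many multiples of $e$. By (GX), there are a multiple $j$ of $e$ and an $n\ge n_0$ with $\sigma^ju\in I_{n!}=I_e$. Hence $u\in I_e$.

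Now replace the system by its $e$-th iterate, and $d$ by $d^e$. This restricts all sequences to the multiples of $e$. Every nonzero element of $R_0$ then has finitely many zero terms. Let $K\subset\mathcal S$ be the fraction field of $R_0$, and let $L$ be the algebraic closure of $\mathbb Q(x)$ in $K$.

**Lemma 9.** *We have $L=\mathbb Q(t)$, where $t$ satisfies (1) and $T_{k+1}/T_k\to d$. Moreover, $x=c_1t^n$ and $\sigma t=ct^d$ for some $n\ge1$ and $c_1,c\in\mathbb Q^*$.*

*Proof.* The field $L$ is finite over $\mathbb Q(x)$, and $\sigma L\subset L$. Since $L$ consists of rational sequences, $\mathbb Q$ is algebraically closed in $L$. So $L$ is the function field of a smooth, projective, geometrically integral curve over $\mathbb Q$. Let $g$ be its genus.

The shift induces a self-map $\psi$ of the curve with $x\circ\psi=x^d$, so $\deg\psi=d$. The set $Z$ of geometric zeros and poles of $x$ satisfies $\psi^{-1}(Z)=Z$. The Riemann–Hurwitz formula gives
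$$2g-2\ge d(2g-2)+(d-1)|Z|.$$
As $|Z|\ge2$, this forces $g=0$ and $|Z|=2$. The unique zero and the unique pole of $x$ are rational points. Hence $L=\mathbb Q(t)$ with $x=c_1t^n$. The identity $\sigma x=x^d$ then gives $\sigma t=ct^d$.

Rescale $t$ so that $t_{k_1}=1$ for some large $k_1$. Then $t_k^n=\alpha^{d^k-d^{k_1}}$ for large $k$. This gives (1) with $T_k=(d^k-d^{k_1})(\log b)/n$. ∎

The ring $R=L[Y,1/\det Y]$ is therefore admissible. We use the notation of §3, with the entries of $Y$ and $1/\det Y$ as generators.

Since $A$ is invertible, $\sigma W_E$ spans $W_E$ over $L$. In coordinates, $\sigma$ thus acts on $W_E$ as an operator $\phi$ of the kind in Proposition 8. The same formula defines $\sigma$ on $W_E\otimes_L\mathcal O$, and $(\sigma u)_k=u_{k+1}$ still holds there.

The elements $\sigma w_i$ form an $L$-basis of $R$, so $R=\bigoplus_{0\le i<d}t^i\sigma(R)$. It follows that $\sigma$ takes coprime pairs to coprime pairs.

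**Lemma 10.** *The ring $R$ is normal, and $\overline R=R\otimes_L\overline L$ is a domain. For every $r\in K^*$ there is $N\ge1$ such that $r^N=P/Q$ with $P,Q\in R$ coprime.*

*Proof.* Since $L$ is algebraically closed in $K$ and has characteristic zero, $K\otimes_L\overline L$ is a field. So $\overline R$ is a domain.

Extend $\sigma$ from $L$ to an automorphism of $\overline L$ fixing $\overline{\mathbb Q}$. Then $\sigma$ acts bijectively on $\overline R$, because it takes a basis to a basis. If an element of $K\otimes_L\overline L$ is fixed by $\sigma$, so is its minimal polynomial over $K$. The coefficients of that polynomial are then constant rational sequences, so the element lies in $\overline{\mathbb Q}$.

By (PV), $\operatorname{Spec}\overline R$ is isomorphic to a linear algebraic group over $\overline L$, which is connected because $\overline R$ is a domain. Such a group is smooth and has finite Picard group [FI]. Hence $R$ is smooth, and in particular normal.

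Every divisor on $\operatorname{Spec}R$ has a positive multiple that becomes principal over a finite extension of $L$. Taking norms shows that a further multiple is principal over $L$.

Now write $\operatorname{div}r=D_0-D_\infty$, with $D_0,D_\infty$ effective and without common component. Choose $N$ and $Q$ with $\operatorname{div}Q=ND_\infty$, and put $P=r^NQ$. By normality, $P$ and $Q$ lie in $R$ and are coprime. ∎

### 5.3. Growth rates

**Proposition 11.**

1. *For nonzero $u\in R\otimes_L\mathcal O$, the sequence $\log|u_k|/T_k$ converges to an element of $\lambda\mathbb Q$.*
2. *For $r\in K$, the sequence $h(r_k)/T_k$ converges to a rational number.*

*Proof.* For part 1, choose $E$ with $u\in W_E\otimes_L\mathcal O$. All the $\sigma^ju$ lie in this space. By Proposition 5, for each fixed $j$ and large $k$,
$$\big|\log|u_{k+j}|+\lambda\operatorname{ord}_0(\sigma^ju)\,T_k\big|\le CT_k,$$
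with $C$ independent of $j$. Divide by $T_{k+j}\sim d^jT_k$. Let $k\to\infty$, and then $j\to\infty$. The limit is $-\lambda\nu(u)$, and $\nu(u)$ is rational by Proposition 8.

For part 2, assume $r\ne0$. By Lemma 10, write $r^N=P/Q$ with coprime $P,Q\in W_E$. Put $n_j=\deg(\sigma^jP,\sigma^jQ)$. By Proposition 7, for each fixed $j$ and large $k$,
$$\big((1-\varepsilon)n_j-C\big)T_k\le Nh(r_{k+j})\le(n_j+C)T_k,$$
with $C$ independent of $j$. Divide by $T_{k+j}$. Let $k\to\infty$, then $j\to\infty$, then $\varepsilon\to0$. We obtain
$$\lim_k\frac{h(r_k)}{T_k}=\frac1N\lim_j\frac{n_j}{d^j}.$$
This is rational by Proposition 8, applied to $W_E^2$. ∎

### 5.4. Conclusion

Suppose that $\mu(\xi)>2$, allowing the value $\infty$. Fix $\varepsilon>0$ with $2+\varepsilon<\mu(\xi)$. By (5), the element $\eta=\ell YF(c_1t^n)$ of $W_1\otimes_L\mathcal O$ satisfies $\eta_k=\xi$. Apply Proposition 6 with $N_1=2dN_0$.

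Choose a sequence of reduced fractions $p/q$ with $q\to\infty$ and
$$-\log|\xi-p/q|/\log q\to\mu(\xi).$$
Since $T_{k+1}/T_k\to d$, each large $q$ satisfies $N_0T_k\le\log q\le N_1T_k$ for some $k$, and $k\to\infty$ with $q$. Along a subsequence, therefore, $p/q=r_k$ for one fixed $r=P/Q\in K$, with $P,Q\in R$.

By Proposition 11, $h(r_k)/T_k$ tends to a rational number $\theta_1$. Along our subsequence $h(r_k)=\log q+O(1)$, so $\theta_1\ge N_0>0$.

Since $\xi$ is irrational, $Q\eta-P\neq0$. Proposition 11, applied to $Q\eta-P$ and to $Q$, gives
$$-\log|\xi-r_k|/T_k\to\lambda\theta_2\quad\text{with }\theta_2\in\mathbb Q.$$
Hence $\mu(\xi)=\lambda\theta_2/\theta_1\in\lambda\mathbb Q$. ∎

## 6. Proof of Theorem B

Put $\xi=\ell F(\alpha)$. Define $x_k$ and $Y_k$ as in §5.1, and put $\ell_k=\ell Y_k$. In this section $t=x$, $L=\mathbb Q(x)$ and $T_k=d^k\log b$. Iterating the functional equation gives
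$$\xi=u_k+\ell_kF(x_k),\qquad u_k=\sum_{j<k}\ell_jB(x_j).$$
The number $u_k$ and the entries $\ell_{k,i}$ of $\ell_k$ have height $O(T_k)$.

### 6.1. The orbit is dense

We claim that for every nonzero homogeneous $\Phi\in\mathbb Q(z)[X_1,\dots,X_m]$, the value $\Phi(x_k,\ell_k)$ vanishes for only finitely many $k$.

Otherwise, by (GX), it vanishes on a progression of some modulus $e$. The nonzero homogeneous polynomial
$$\Psi(z,X)=\prod_{i=0}^{e-1}\Phi\big(z^{d^i},\,XA(z)\cdots A(z^{d^{i-1}})\big)$$
then satisfies $\Psi(x,\ell Y)=0$ in the subring $L[Y,1/\det Y]$ of $\mathcal S$.

Tensor this ring over $L$ with $\Bbbk=\bigcup_n\overline{\mathbb Q}(x^{1/n})$. As in §5.2, $\sigma$ takes a basis to a basis, so it acts bijectively on the result. The quotient by a maximal proper $\sigma$-stable ideal is a Picard–Vessiot ring. By (PV), there is an invertible $Y_*$ such that $\Psi(x,\ell gY_*)=0$ for all $g\in SL_m(\overline\Bbbk)$. The vectors $\ell gY_*$ represent every point of $\mathbb P^{m-1}(\overline\Bbbk)$. So $\Psi=0$, a contradiction.

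In particular $\ell_{k,1}\ne0$ for large $k$. Put $y_{i,k}=\ell_{k,i}/\ell_{k,1}$. By the claim, $R=L[y_2,\dots,y_m]$ is admissible and is a polynomial ring over $L$. All of §3 applies to it, with the monomials as basis. Put
$$\eta=f_1(t)+y_2f_2(t)+\dots+y_mf_m(t)\in W_1\otimes_L\mathcal O.$$
We may also regard $\eta$ as a power series in $t$ over $\mathbb Q(y)$. Hankel determinants are homogeneous, so $\eta$ is non-rational and $\rho(\eta)=\rho(F)=:\rho$.

The affine map $\psi_k(r)=u_k+\ell_{k,1}r$ takes $\eta_k$ to $\xi$. There is a constant $c_0$ such that, for large $k$, both $\psi_k$ and $\psi_k^{-1}$ change heights and logarithms of distances by at most $c_0T_k$. We may also assume that $\log(1+|\eta_k|)\le c_0T_k$.

Let $r=P/Q\ne0$, with $P,Q$ coprime in $\mathbb Q[t,y]$ and of degree at most $E$ in $y$. Put
$$n=\max(\deg_tP,\deg_tQ)=\deg(P,Q),\qquad\omega=\operatorname{ord}_{t=0}(\eta-r).$$
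Apply Proposition 5 to $Q\eta-P$ and $Q$, and Proposition 7 to $(P,Q)$. For $0<\delta<1$ and large $k$, this gives
$$\big|\log|\eta_k-r_k|+\lambda\omega T_k\big|\le CT_k,\qquad\big((1-\delta)n-C\big)T_k\le h(r_k)\le(n+C)T_k.\tag{6}$$
The constant $C$ depends on $E$ and $\delta$ but not on $r$.

### 6.2. Irrationality

Suppose that $\xi\in\mathbb Q$. Then $\eta_k$ is rational of height $O(T_k)$. Take $N_0$ from Proposition 6, with $\varepsilon=1$. For a suitable $N_1$ and all large $k$, we can write $\eta_k=p/q$, not necessarily in lowest terms, with $N_0T_k\le\log q\le N_1T_k$.

Hence $Q_k\eta_k=P_k$ infinitely often, for some fixed $P,Q\in R$ with $Q\ne0$. Proposition 5 forces $Q\eta=P$. This is impossible, because $\eta$ is non-rational.

### 6.3. Upper bound

Suppose that $2<\kappa'<\kappa<\mu(\xi)$. Take $E$ and $N_0$ from Proposition 6 with $\varepsilon=\kappa'-2$. Fix $\delta$, and let $N$ be large.

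There are infinitely many $\theta\in\mathbb Q$ with $\log|\xi-\theta|\le-\kappa h(\theta)$. For each one of large height, choose $k$ with $NT_k\le h(\theta)<dNT_k$. Write $\psi_k^{-1}(\theta)=p/q$ in lowest terms. If $N$ is large enough in terms of $c_0,\kappa,\kappa'$, then
$$(N-2c_0)T_k\le\log q\le(dN+c_0)T_k,\qquad\log|\eta_k-p/q|\le-\kappa'h(p/q).$$

Take also $N\ge N_0+2c_0$. By Proposition 6, infinitely many of these fractions equal $r_k$ for one fixed nonzero quotient $r$ of elements of $W_E$. Cancelling common factors does not increase degrees in $y$, so (6) applies to $r$. It gives
$$n\ge N-2c_0-C,\qquad\lambda\omega+C\ge\kappa'\big((1-\delta)n-C\big).$$
Here $C$ is independent of $N$. Let $N\to\infty$, apply (H), and then let $\delta\to0$. We obtain $\lambda(1+\rho)\ge\kappa'$. Therefore
$$\mu(\xi)\le\max\{2,\lambda(1+\rho)\}.$$

### 6.4. Lower bound

Since $\mu(\xi)\ge2$ and $\lambda\le1$, it suffices to prove that $\mu(\xi)\ge\lambda\kappa$ whenever $2<\kappa<1+\rho$.

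By (H), there are fractions $r=P/Q$, with $P,Q$ coprime in $\mathbb Q[t,y]$, for which $n$ is arbitrarily large and $\omega\ge\kappa n$. We first bound their degrees in $y$.

By (2), choose $E$ such that $s=s_{E-1}$ and $s'=s_E$ satisfy $s+s'<\kappa s$. Consider the matrix whose columns are the coordinates of
$$Qw_l\quad(l\le s')\qquad\text{and}\qquad Pw_i\quad(i\le s).$$
Each minor of size $s+s'$ is a polynomial in $t$ of degree at most $(s+s')n$. Column operations over $\mathbb Q[[t]]$ replace $Pw_i$ by $(P-Q\eta)w_i$. So each such minor is divisible by $t^{s\omega}$. Since $s\omega>(s+s')n$, all these minors vanish.

The columns are therefore dependent over $L$, so $r$ is a quotient of two elements of $W_E$. By coprimality, $P,Q\in W_E$.

Now (6) holds with a constant independent of $r$. With $C'=C+c_0$, it gives, for large $k$,
$$h(\psi_k(r_k))\le(n+C')T_k,\qquad\log|\xi-\psi_k(r_k)|\le-(\lambda\kappa n-C')T_k.$$
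Since $\xi$ is irrational, $\mu(\xi)\ge(\lambda\kappa n-C')/(n+C')$. Letting $n\to\infty$ completes the proof. ∎

## 7. Proofs of Corollaries 2 and 3

**Corollary 2.** For large $k$, the point $\alpha^{d^k}$ is regular and has the same $\lambda$ as $\alpha$. By Theorem B with $m=1$, the number $\xi'=f(\alpha^{d^k})$ is irrational and has the stated exponent.

Write $f(z)=A_k(z)f(z^{d^k})+B_k(z)$ with $A_k,B_k\in\mathbb Q(z)$. If $A_k$ or $B_k$ had a pole at $\alpha$, the leading polar coefficient on the right would be a nontrivial rational combination of $1$ and $\xi'$. Then $f$ would have a pole at $\alpha$. Hence $f(\alpha)=A_k(\alpha)\xi'+B_k(\alpha)$, which is rational or has the same exponent as $\xi'$. ∎

**Corollary 3.** By (H), $\rho$ is unchanged when a series is multiplied by a nonzero rational function or a rational function is added to it.

The Thue–Morse, paperfolding and Stern series satisfy first-order equations whose singularities lie at $0$ or at roots of unity. They have $\rho=1$ by [BHWY, proofs of Theorems 2.2–2.4]. So Theorem B applies with $m=1$.

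The $\pm1$ Rudin–Shapiro series and the Baum–Sweet series satisfy, respectively,
$$f(z)=(1-z)f(z^2)+2zf(z^4),\qquad f(z)=zf(z^2)+f(z^4).$$
Take $F=(f(z),f(z^2))^T$. In both cases every $\alpha$ is regular. Roques [Ro] proved that the Galois groups are $GL_2$ and $\{\pm1,\pm i\}\cdot SL_2$, respectively. It remains to show that $\rho(F)=1$.

A Hankel determinant that is nonzero after specialisation, or after reduction modulo $2$, is itself nonzero. In particular $\rho(F)\le\rho(f)$.

The Baum–Sweet series modulo $2$ is non-rational and has bounded partial quotients in the variable $1/z$ [BS]. By (H), it has $\rho=1$. Hence $\rho(f)=1$.

For the Rudin–Shapiro series, put $g=\frac12\big((1-z)^{-1}-f\big)$, which has coefficients in $\{0,1\}$. Its reduction $\bar g$ modulo $2$ satisfies
$$(1+z)^5\bar g^2+(1+z)^4\bar g+z^3=0.$$
It is non-rational, because the Rudin–Shapiro sequence is not eventually periodic. Liouville's inequality for quadratic power series and (H) give $\rho(\bar g)=1$. Hence $\rho(f)=\rho(g)=1$.

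In all cases, Theorem B gives the exponent $\max\{2,2\lambda\}=2$. ∎
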